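\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\W}{\mathrm{W}}
\DeclareMathOperator{\wt}{wt}

\title{Renormalised solutions of chemical reaction networks\\ with diffusion need not be unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mass action reaction--diffusion systems which dissipate entropy have global renormalised solutions, and these agree with the classical solution while it exists. Whether they are unique has been an open question. We show that they need not be, even for smooth, strictly positive initial data and a reversible, mass conserving network of deficiency zero. In our examples a continuum of solutions branches from a single singular point, across which each is a weak solution satisfying the entropy balance with equality. Trimolecular reactions suffice in every dimension $N\geq 2$, and tetramolecular reactions in dimension one; neither number can be lowered. The main tool is an inheritance result: an unstable self-similar singularity survives when reactions are split using fast intermediates, and causes nonuniqueness in the enlarged network.
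\end{abstract}

\section{Introduction}

Reversible chemical reaction networks (CRNs) of deficiency zero are among the best behaved models in chemistry. When well stirred and given mass action kinetics, they have one equilibrium in each positive stoichiometric class, and their entropy is a Lyapunov function \cite{HJ,Feinberg}. Much less is understood when the species diffuse at different rates. The entropy still decreases, but it no longer gives pointwise bounds \cite{Pierre}.

Global classical solutions of mass conserving systems are known to exist under extra hypotheses, for example: (i) at most quadratic rates \cite{CGV,Souplet,FMT}; (ii) at most cubic rates in one space dimension \cite{STY}; or (iii) diffusion constants which are close to each other \cite{CDF,FLS}. For general networks which dissipate entropy, Fischer \cite{F15} constructed global \emph{renormalised} solutions. This left the question of their uniqueness. In \cite{F17} he gave a partial answer: a renormalised solution coincides with a strong solution for as long as the latter exists. Later work, such as the recent treatment of interface conditions by Hopf and Tang \cite{HT}, has widened the scope of this weak--strong principle. To our knowledge the question itself has remained open.

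Here we answer it negatively. Informally:
\begin{quote}
A smooth, positive initial state of a closed, detailed balanced, mass action system with diffusion need not determine its future.
\end{quote}

The approach comes from the theory of inheritance in CRNs, which transfers behaviours from a network to its enlargements \cite{FW,BP}. Banaji \cite{Banaji} proved that nondegenerate equilibria and periodic orbits survive when reactions are split into two steps joined by new intermediates. He makes the second step fast, so that the intermediates are scarce, and removes the fast rates from the remaining equations by a linear change of variables. We apply this idea near a singularity of a PDE. If the second step consumes a species which blows up, it becomes fast without any change of rate constants, and a power of the distance to the singularity plays the role of the small parameter. We may therefore design a singularity in a network which is neither reversible nor conservative, and obtain both properties afterwards by enlargement.

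The other ingredients also have a history. By weak--strong uniqueness, any example with smooth data must lose regularity. Pierre and Schmitt \cite{PS97,PS23} showed that unequal diffusion can cause blow-up despite dissipation of mass. Their systems are not detailed balanced CRNs, but we follow them in choosing self-similar functions first and the nonlinearity second. To find the nonlinearity we adapt the Lotka--Volterra embedding of Brenig and Goriely \cite{BG}. That instability of a forward self-similar solution should cause nonuniqueness is an idea of Jia and \v{S}ver\'ak \cite{JS}, carried out for the forced Navier--Stokes equations in \cite{ABC}. For the scalar equation $u_t=\Delta u+u^p$, which does not conserve mass, self-similar continuation past blow-up and multiple continuations appear in \cite{GV,FM}. Nonuniqueness has also recently been announced for renormalised solutions of the Boltzmann equation \cite{OAI}, and for weak solutions of a degenerate cross-diffusion system \cite{CJSY}.

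The main result, Theorem~\ref{main}, is stated in Section~\ref{secmain}. The inheritance result, Theorem~\ref{inherit}, is stated in Section~\ref{secinherit} and proved in Appendix~\ref{app}. In Section~\ref{secex} we build the networks to which it is applied.

\section{Statement of the main result}\label{secmain}

We identify a complex with its vector $\alpha$ of nonnegative integer coefficients, and call $\sum_i\alpha_i$ its \emph{molecularity}. If $c$ is the vector of concentrations, a mass action reaction $\alpha\to\beta$ with rate constant $k>0$ contributes $kc^\alpha(\beta-\alpha)$ to the vector field $F$ of the network. Throughout, $\Omega\subset\R^N$ is a bounded domain with smooth boundary, and we study
\begin{equation}\label{RD}
\partial_tc_i-d_i\Delta c_i=F_i(c)\ \text{ in }\Omega,\qquad \partial_\nu c_i=0\ \text{ on }\partial\Omega,
\end{equation}
with constants $d_i>0$. Rate constants and diffusion constants are regarded as part of a CRN.

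We call a CRN \emph{independent} if it consists of reversible reactions $\alpha\rightleftharpoons\beta$ whose vectors $\beta-\alpha$ are linearly independent. Such a network has deficiency zero. It is detailed balanced for all rate constants, since the linear equations $(\beta-\alpha)\cdot\log c^*=\log(k^+/k^-)$ can be solved for a positive vector $c^*$. Consequently
\begin{equation}\label{entcond}
\textstyle\sum_iF_i(c)\log(c_i/c_i^*)\leq0.
\end{equation}
Put $e_i=c_i\log(c_i/c_i^*)-c_i+c_i^*$. Positive classical solutions obey the entropy balance
\begin{equation}\label{balance}
\Big[\int_\Omega\sum_ie_i\Big]_0^t=-\int_0^t\!\!\int_\Omega\sum_i\Big(4d_i|\nabla\sqrt{c_i}|^2-F_i(c)\log(c_i/c_i^*)\Big).
\end{equation}

Following \cite{F15,F17}, consider nonnegative functions with $c_i\in L^\infty_tL^1_x$ and $\sqrt{c_i}\in L^2_tH^1_x$, locally in time. They form a \emph{weak solution} if $F(c)$ is integrable and \eqref{RD} holds weakly. They form a \emph{renormalised solution} with initial value $c_{\rm in}$ if, for every smooth $\xi$ with compactly supported derivative,
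\[
\partial_t\xi(c)=\sum_i\operatorname{div}\big(d_i\partial_i\xi(c)\nabla c_i\big)-\sum_{i,j}d_i\partial_i\partial_j\xi(c)\nabla c_i\cdot\nabla c_j+\sum_i\partial_i\xi(c)F_i(c)
\]
holds weakly, with no flux through $\partial\Omega$ and initial value $\xi(c_{\rm in})$. Theorem~1 of \cite{F15} states that, under \eqref{entcond}, every nonnegative initial value of finite entropy has a renormalised solution on $[0,\infty)$.

\begin{thm}\label{main}
Let $N\geq1$ and $p\geq3$ be integers, with $p\geq4$ if $N=1$. For every sufficiently large $d$ there is an independent mass action CRN, with all complexes of molecularity $p$, one diffusion constant equal to $d$ and all others equal to $1$, which has the following property.

For every $\Omega\subset\R^N$ and $x_1\in\Omega$, there exist times $0<t_1<t_2$, a smooth, strictly positive initial value $c_{\rm in}$ on $\overline\Omega$, and global renormalised solutions $c^s$ $(0\leq s\leq1)$ of \eqref{RD} with this initial value, such that:
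\begin{enumerate}
\item[(i)] the $c^s$ coincide for $t<t_1$, but no two of them coincide on $\Omega\times(t_1,t_2)$;
\item[(ii)] on $\overline\Omega\times[0,t_2]$, each $c^s$ is smooth and strictly positive except at the point $(x_1,t_1)$, and
\[
|c^s|\leq C\big(|x-x_1|^2+|t-t_1|\big)^{-a},\qquad a=\tfrac{2}{2p-3};
\]
\item[(iii)] on $[0,t_2]$, each $c^s$ is a weak solution, every reaction rate is integrable, and \eqref{balance} holds for every $t$.
\end{enumerate}
The same is true for any prescribed $d>1$, provided $p$ is sufficiently large.
\end{thm}

The proof is completed in Section~\ref{secproof}. Since all complexes have the same molecularity, the networks satisfy $\sum_iF_i=0$.

\begin{remark}[The molecularities are optimal]
A mass conserving mass action system has global classical solutions if its rates are at most quadratic \cite[Theorem~1.1]{FMT}, or at most cubic when $N=1$ \cite[Theorem~1.1]{STY}. The same holds if $d=1$, since $\sum_ic_i$ then solves the heat equation. In each case, weak--strong uniqueness \cite{F17} rules out the conclusion of Theorem~\ref{main}.
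\end{remark}

\begin{remark}[The definition of solution is not to blame]
By (iii), requiring integrable rates or the entropy equality does not restore uniqueness. In fact no rule for selecting solutions with finite entropy data can both extend the classical solutions and depend continuously on the data in $L^1$ at each time. To see this, choose $\tau\in(0,t_2-t_1)$ with $c^0(t_1+\tau)\neq c^1(t_1+\tau)$. As $2a<N$, (i) and (ii) show that the smooth positive data $c^0(t_1+\varepsilon)$ and $c^1(t_1+\varepsilon)$ have the same limit in $L^1$ as $\varepsilon\downarrow0$. For small $\varepsilon$ their classical solutions exist up to time $\tau$, at which they converge to $c^0(t_1+\tau)$ and $c^1(t_1+\tau)$ respectively.
\end{remark}

\section{An inheritance result for singular solutions}\label{secinherit}

Let $O$ be the origin of $\R^N\times\R$, and define
\[
\rho(x,t)=(t^2+|x|^4)^{1/2},\qquad N_*=\min\{1,N/2\}.
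\]
A function on $\R^{N+1}\setminus\{O\}$ has \emph{weight} $\mu$ if $\varphi(\sqrt r\,x,rt)=r^{-\mu}\varphi(x,t)$ for all $r>0$. If it is also continuous and positive, it is bounded above and below by positive multiples of $\rho^{-\mu}$. When species are assigned weights $a_i$, a complex $\alpha$ and the monomial $u^\alpha$ are given the weight $\wt(\alpha)=\sum_i\alpha_ia_i$.

Let $\cR$ be a mass action CRN with vector field $f$ and diffusion matrix $D=\operatorname{diag}(d_i)$. Suppose its species have weights $a_i\in(0,N_*)$, and that every monomial of $f_i$ has weight $a_i+1$. A \emph{profile} of $\cR$ is a smooth, positive solution $U$ of
\[
\partial_tU-D\Delta U=f(U)\quad\text{on }\R^{N+1}\setminus\{O\}
\]
in which $U_i$ has weight $a_i$. Thus a profile blows up at $O$ and continues beyond it. We call it \emph{unstable} if the linearised equation $\partial_tv-D\Delta v=f'(U)v$ has a solution on $t\geq1$, with continuous, compactly supported initial value, which is bounded on bounded time intervals but is not bounded.

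Now consider a larger mass action CRN $\cR'$. Its species are the \emph{old species} of $\cR$, some \emph{by-products}, and some \emph{intermediates} $\Y_1,\dots,\Y_m$. We write $u$ for the concentrations of the old species and by-products together, and $y$ for those of the intermediates. We extend $D$ to the by-products using their diffusion constants, and extend $f$ and $U$ by zero. Suppose that $\Y_r$ occurs only in the two steps
\begin{equation}\label{split}
\alpha_r\rightleftharpoons\alpha_r'+\Y_r,\qquad \Y_r+\beta_r\rightleftharpoons\beta_r',
\end{equation}
where $\alpha_r,\alpha_r',\beta_r,\beta_r'$ contain no intermediates. The net rates of these steps are
\[
j_r=k_ru^{\alpha_r}-k_r'u^{\alpha_r'}y_r,\qquad \tilde\jmath_r=\ell_ru^{\beta_r}y_r-\ell_r'u^{\beta_r'}.
\]
Let $F^u$ denote the $u$-components of the vector field of $\cR'$, and put
\[
\zeta_r=\beta_r'-\beta_r,\qquad \Phi(u,y)=F^u(u,y)+\sum_r\zeta_r(j_r-\tilde\jmath_r).
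\]
So $\Phi$ is the field obtained if each second step follows the first instantly.

\begin{thm}\label{inherit}
Let $\cR$ have an unstable profile $U$. Give the intermediates weight $0$, and suppose that the by-products can be given weights in $(0,N_*)$ such that:
\begin{enumerate}
\item[(H1)] every monomial of $\Phi_i-f_i$ has weight less than $a_i+1$;
\item[(H2)] each $\beta_r$ is nonzero and involves only old species, and $\omega_r:=\wt(\beta_r)$ satisfies
\[
\wt(\alpha_r)\leq\omega_r,\qquad\wt(\beta_r')\leq\omega_r,\qquad\wt(\alpha_r')<\omega_r<1+N/2;
\]
\item[(H3)] each species with a nonzero entry in $\zeta_r$ has the same diffusion constant as $\Y_r$.
\end{enumerate}
Let $0\in\Omega$. Then, for some $\gamma,T>0$, the system \eqref{RD} for $\cR'$ has smooth, positive solutions $(u^s,y^s)$ $(0\leq s\leq1)$ on $(\overline\Omega\times(-T,T])\setminus\{O\}$. They are pairwise distinct, coincide for $t<0$, and satisfy
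\begin{equation}\label{asym}
|u_i^s-U_i|\leq C\rho^{\gamma-a_i},\qquad|y^s|\leq C.
\end{equation}
\end{thm}

\begin{remark}[Comparison with splitting in ODEs]
Theorem~1 of \cite{Banaji} needs large rate constants and a nondegenerate limit set. Neither is needed here: the perturbation dies out near $O$, and we may choose the exponent $\gamma$ to avoid resonances. Hypothesis (H3) is new. It ensures that the change of variables in \cite{Banaji} commutes with diffusion. We also allow the second step in \eqref{split} to take up reactants not produced by the first.
\end{remark}

\subsection{Making a network reversible and conservative}

From here until the appendix, let
\[
b=\frac1{2p-3},\qquad a=2b,\qquad\text{so that}\quad(p-2)a+b=1.
\]
The restrictions on $p$ in Theorem~\ref{main} say precisely that $a<N_*$.

Given $\eta>0$ and a real matrix $(A_{ij})_{0\leq i,j\leq n}$, define a network $\cR$ on $\X_1,\X_2,\X_3,\Z_0,\dots,\Z_n$ as follows. It has two reversible reactions, which we call the \emph{pump},
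\begin{equation}\label{pump}
\begin{aligned}
(p-1)\X_1+\Z_1&\rightleftharpoons(p-2)\X_2+\X_3+\Z_1,\\
(p-1)\X_2+\Z_2&\rightleftharpoons(p-2)\X_1+\X_3+\Z_2,
\end{aligned}
\end{equation}
with forward rate constants $1$ and backward rate constants $\eta$. For each nonzero $A_{ij}$, it has one irreversible reaction with rate constant $|A_{ij}|$:
\begin{align}
\Z_i+\Z_j+(p-2)\X_1&\to\Z_j+(p-2)\X_1&&\text{if }A_{ij}<0,\label{death}\\
\Z_i+\Z_j+(p-2)\X_1&\to2\Z_i+\Z_j+(p-2)\X_1&&\text{if }A_{ij}>0.\label{birth}
\end{align}
The species $\X_2$ has diffusion constant $d$. Every other species, including those added below, has diffusion constant $1$.

\begin{cor}[Closing the network]\label{close}
Suppose that $\cR$ has an unstable profile in which each $\X_i$ has weight $a$ and each $\Z_i$ has weight $b$. Form $\cR'$ by replacing each reaction \eqref{death} with
\begin{equation}\label{death2}
\Z_i+\Z_j+(p-2)\X_1\rightleftharpoons\Z_j+(p-1)\W_{ij},
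\end{equation}
and splitting each reaction \eqref{birth} into
\begin{equation}\label{birth2}
\begin{aligned}
\Z_i+\Z_j+(p-2)\X_1&\rightleftharpoons\Z_i+\Z_j+(p-3)\X_1+\Y_{ij},\\
\Y_{ij}+(p-1)\X_1&\rightleftharpoons\Z_i+(p-1)\W_{ij}.
\end{aligned}
\end{equation}
Reaction \eqref{death2} and the first step of \eqref{birth2} have forward rate constant $|A_{ij}|$, and the other new rate constants are arbitrary. Then $\cR'$ is independent, all its complexes have molecularity $p$, and the conclusion of Theorem~\ref{inherit} holds for it.
\end{cor}

\begin{proof}
The molecularities are clear. In a vanishing combination of reaction vectors, the $\W_{ij}$-coordinates force the coefficients of \eqref{death2} and of the second steps in \eqref{birth2} to be zero. The $\Y_{ij}$-coordinates then do the same for the first steps. The two vectors from \eqref{pump} are independent, so $\cR'$ is independent.

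Give the by-products $\W_{ij}$ a weight $a_{\W}$ with $b<a_{\W}<1/(p-1)$. Note that $a_{\W}<a$. Hypothesis (H3) holds because $\X_2$ does not occur in \eqref{birth2}. For (H2), we have
\[
\omega_r=\wt(\alpha_r)=1+b,\qquad\wt(\alpha_r')=1-b,\qquad\wt(\beta_r')=b+(p-1)a_{\W}<1+b.
\]
For (H1), two kinds of term occur in $\Phi-f$. The backward rates of \eqref{death2} and of the first steps have weight less than $1+b$, which is permitted in every component. The forward rates have weight $1+b$. In the $\Z$-components they cancel against $f$, so they remain only in the components of $\X_1$ and $\W_{ij}$, whose weights exceed $b$.
\end{proof}

\section{The examples}\label{secex}

We now choose $\eta$ and $(A_{ij})$ so that $\cR$ has an unstable profile, assuming either of the hypotheses on $(p,d)$ in Theorem~\ref{main}. The pump converts $\X_1$ into the more mobile $\X_2$ away from the origin, and converts it back near the origin. The species $\Z_i$ control where each conversion occurs.

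Write $H_d=\partial_t-d\Delta$, and let $K_d$ denote convolution on $\R^{N+1}$ with its heat kernel $G_d$. We have $G_d\leq C\rho^{-N/2}$ and $|\nabla G_d|\leq C\rho^{-(N+1)/2}$, and $\{\rho<r\}$ has volume $Cr^{1+N/2}$. The usual estimate for a convolution of two powers therefore gives, for $0<\mu<N/2$,
\begin{equation}\label{K}
|h|\leq\rho^{-\mu-1}\quad\Longrightarrow\quad|K_dh|\leq C\rho^{-\mu},\quad|\nabla K_dh|\leq C\rho^{-\mu-1/2}.
\end{equation}
Here $K_dh$ is continuous off $O$, and smooth wherever $h$ is.

If $\varphi$ is smooth off $O$ and has weight $\mu\in(0,N/2)$, then $\varphi=K_dH_d\varphi$. Indeed, cutting off $\{\rho<r\}$ produces errors $O(r^{N/2-\mu})$, so the difference of the two sides solves the heat equation across $O$. It is thus bounded near $O$, and having positive weight, it vanishes.

\subsection{The pump}

If the reactions \eqref{pump} have net rates $J_1$ and $J_2$, the concentrations of $\X_1,\X_2,\X_3$ in $\cR$ satisfy
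\begin{equation}\label{flux}
H_1u_1=-(p-1)J_1+(p-2)J_2,\quad H_du_2=(p-2)J_1-(p-1)J_2,\quad H_1u_3=J_1+J_2.
\end{equation}
The first two equations determine $J_1,J_2$ from $u_1,u_2$. With $\lambda=(p-1)/(p-2)$, both rates are positive if and only if
\begin{equation}\label{ineq}
\lambda H_1u_1+H_du_2<0,\qquad H_1u_1+\lambda H_du_2<0.
\end{equation}

\begin{lemma}\label{back}
There are smooth, positive functions $u_1,u_2$ of weight $a$ on $\{t\leq0\}\setminus\{O\}$, even in $x$, which satisfy \eqref{ineq}.
\end{lemma}

\begin{proof}
By rescaling $x$, we may replace $(1,d)$ with any pair of diffusion constants in the same ratio. Put $\tau=-t$, $R=\tau+|x|^2$ and $\theta=|x|^2/R\in[0,1]$.

\emph{Fixed $p$ and large $d$.} As $a<N_*$, we can choose $\sigma$ with $\max\{0,1-N/2\}<\sigma<1-a$. For small $\varepsilon>0$, and with $r=|x|/\sqrt\tau$, define
\[
M=R^\sigma(\tau+\varepsilon|x|^2)^{-a-\sigma}=\tau^{-a}M_1(r),\qquad M_1(r)=(1+r^2)^\sigma(1+\varepsilon r^2)^{-a-\sigma}.
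\]
We have $\Delta(1+r^2)^\sigma=2\sigma(1+r^2)^{\sigma-2}\big(N+(N+2\sigma-2)r^2\big)$, and the product rule gives
\[
\Delta M_1\geq M_1\left(\frac{2\sigma(N+2\sigma-2)}{1+r^2}-\frac{(2N+8)\varepsilon}{1+\varepsilon r^2}\right).
\]
Let $g=\min\{\lambda\Delta M,\lambda^{-1}\Delta M\}=\tau^{-a-1}g_1(r)$. On $[0,1]$, $g_1$ has a positive lower bound independent of small $\varepsilon$. Its negative part satisfies
\[
\int_1^\infty(g_1)_-\,r^{2a-1}dr\leq C\varepsilon\int_0^\infty\frac{r^{2a+2\sigma-1}}{(1+\varepsilon r^2)^{a+\sigma+1}}\,dr\leq C\varepsilon^{1-a-\sigma}.
\]
So we may fix $\varepsilon$ such that
\[
\int_{-\infty}^tg(x,t')\,dt'=2|x|^{-2a}\int_0^{|x|/\sqrt\tau}g_1(r)\,r^{2a-1}dr>0\qquad(x\neq0,\ t\leq0).
\]
The left side is also positive for $x=0$. Being continuous and of weight $a$, it is at least $C^{-1}R^{-a}$.

Now $R^{a+1}g$ is a continuous function of $\theta\in[0,1]$. Approximate it uniformly, and strictly from below, by a polynomial $\sum_kP_k\theta^k$, and set
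\[
u_1=\int_{-\infty}^tR^{-a-1}\sum_kP_k\theta^k\,dt'=R^{-a}\sum_k\frac{P_k\theta^k}{a+k}.
\]
For a close enough approximation, $u_1>0$, and $\partial_tu_1<g$. Take diffusion constants $(\delta,1/\delta)$, where $\delta=d^{-1/2}$, and put $u_2=\delta M$. Then
\[
H_\delta u_1=\partial_tu_1-\delta\Delta u_1,\qquad H_{1/\delta}u_2=\delta\,\partial_tM-\Delta M.
\]
At $\delta=0$ these expressions satisfy \eqref{ineq}, because $\partial_tu_1<g$. By homogeneity and compactness of $\{R=1,\ t\leq0\}$, they do so for all small $\delta$.

\emph{Fixed $d>1$ and large $p$.} Take diffusion constants $(\delta,d\delta)$, choose $1<\kappa<d$, and put
\[
u_1=R^{-a}(d-\kappa\theta),\qquad u_2=R^{-a}(1+\theta).
\]
We have $R\,\partial_t\theta=\theta$ and $R\Delta\theta=(1-\theta)(2N-8\theta)$. At $a=0$, therefore,
\[
R\,(H_\delta u_1+H_{d\delta}u_2)=-(\kappa-1)\theta-\delta(d-\kappa)(1-\theta)(2N-8\theta).
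\]
This is negative for $\theta\leq1/8$. It is negative on the rest of $[0,1]$ once $\delta$ is fixed small enough. As $p\to\infty$ we have $a\to0$ and $\lambda\to1$, so \eqref{ineq} holds for large $p$.
\end{proof}

Next we continue these functions past the singularity and make them algebraic. Let $\cP$ be the algebra of polynomials in $x_1/\sqrt\rho,\dots,x_N/\sqrt\rho$ and $t/\rho$. Since $\partial_t\rho=t/\rho$ and $\nabla\rho=2|x|^2x/\rho$, time derivatives map $\rho^{-\mu}\cP$ into $\rho^{-\mu-1}\cP$, and space derivatives map it into $\rho^{-\mu-1/2}\cP$. By the Weierstrass theorem, any smooth function of weight $\mu$ can be approximated by elements of $\rho^{-\mu}\cP$, in $C^4$ near the compact hypersurface $\Sigma=\{\rho=1\}$.

\begin{lemma}\label{whole}
The system \eqref{flux} has a solution on $\R^{N+1}\setminus\{O\}$ consisting of positive functions $U_1,U_2,U_3\in\rho^{-a}\cP$ and $J_1,J_2\in\rho^{-a-1}\cP$.
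\end{lemma}

\begin{proof}
Take $u_1,u_2$ from Lemma~\ref{back}, and extend the corresponding $J_1,J_2$ by zero to $t>0$. Apply $K_1$ and $K_d$ to the first two right-hand sides in \eqref{flux}. By Duhamel's formula the results equal $u_1,u_2$ for $t\leq0$. For $t>0$ they are the heat flows of $u_1(\cdot,0)$ and $u_2(\cdot,0)$. So they are continuous and positive on $\Sigma$.

Approximate each $J_i$ on $\Sigma$, boundedly and almost everywhere, by smooth, positive functions even in $x$, and extend these with weight $a+1$. The resulting $u_i$ converge uniformly on $\Sigma$, because the functions $G_d((x,t)-\cdot\,)\rho^{-a-1}$, for $(x,t)\in\Sigma$, are uniformly integrable and have uniformly small tails. We may therefore assume that $u_1,u_2$ are smooth, positive, even in $x$, and satisfy \eqref{ineq} on all of $\R^{N+1}\setminus\{O\}$.

To keep the third equation exact under approximation, we use a potential for $u_2$. For $\tau>0$ let
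\[
g_\tau(x,t)=\int_{\R^N}G_1(x',\tau)\,u_2(x-x',t-\tau)\,dx'=\tau^{-a}g_1(x/\sqrt\tau,t/\tau).
\]
Since $u_2\leq C|x|^{-2a}$ and $2a<N$, we have $g_\tau\leq C\tau^{-a}$. The function $g_1$ is smooth near $O$ and even in $x$, so $g_\tau-g_\tau(O)=O(\tau^{-a-1})$ as $\tau\to\infty$, locally uniformly. Hence
\[
\Psi=\int_0^\infty\big(g_\tau-g_\tau(O)\big)\,d\tau
\]
converges and has weight $a-1$. From $H_1g_\tau=-\partial_\tau g_\tau$ we get $H_1\Psi=u_2$ in distributions. In particular $\Psi$ is smooth off $O$.

Choose $\tilde\Psi\in\rho^{1-a}\cP$ close to $\Psi$, and $U_1\in\rho^{-a}\cP$ close to $u_1$. Put
\[
U_2=H_1\tilde\Psi,\qquad U_3=-H_d\tilde\Psi-U_1,
\]
and redefine $J_1,J_2$ from $U_1,U_2$ by the first two equations of \eqref{flux}. For close enough approximations, $U_1,U_2,J_1,J_2$ are positive. Finally, $H_1U_3=-H_dU_2-H_1U_1=J_1+J_2$, and so $U_3=K_1(J_1+J_2)>0$.
\end{proof}

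\subsection{The catalysts}

\begin{lemma}\label{cat}
There exist $\eta$, $n$ and $(A_{ij})$ for which $\cR$ has an unstable profile, with weights $a$ for the $\X_i$ and $b$ for the $\Z_i$.
\end{lemma}

\begin{proof}
The monomials of $f$ have the required weights because $(p-2)a+b=1$. Take the functions in Lemma~\ref{whole}, and fix $\eta>0$ so small that
\[
B_1=U_1^{p-1}-\eta U_2^{p-2}U_3,\qquad B_2=U_2^{p-1}-\eta U_1^{p-2}U_3
\]
are positive. Then $z_1=J_1/B_1$ and $z_2=J_2/B_2$ have weight $b$. With these concentrations of $\Z_1$ and $\Z_2$, the pump has net rates $J_1$ and $J_2$, so the equations for the $\X_i$ hold. The equations for the $\Z_i$ are
\begin{equation}\label{LV}
H_1z_i=z_i\,U_1^{p-2}\sum_jA_{ij}z_j.
\end{equation}

Let $\varphi_1,\dots,\varphi_l$ be the positive functions
\[
\rho,\ U_1,\ J_1,\ J_2,\ B_1,\ B_2,\quad 2+x_1/\sqrt\rho,\ \dots,\ 2+x_N/\sqrt\rho,\ 2+t/\rho.
\]
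Each is a power of $\rho$ times a positive element of $\cP$. Let $\Pi$ be the product of these elements. For any $z=\prod_k\varphi_k^{n_k}$ with real exponents,
\[
\frac{H_1z}{z}=\sum_kn_k\left(\frac{H_1\varphi_k}{\varphi_k}+\frac{|\nabla\varphi_k|^2}{\varphi_k^2}\right)-\Big|\sum_kn_k\frac{\nabla\varphi_k}{\varphi_k}\Big|^2.
\]
This lies in $\rho^{-1}\Pi^{-2}\cP_L$, where $\cP_L$ denotes the polynomials of degree at most $L$, for some $L$ \emph{independent of the exponents}.

Let $z_3,\dots,z_n$ be the functions $\rho^{-1}\Pi^{-2}U_1^{2-p}\pi$, where $\pi$ ranges over products of at most $L$ factors, with repetition, from the last $N+1$ functions in the list. They have weight $b$, and the functions $U_1^{p-2}z_j$ $(j\geq3)$ span $\rho^{-1}\Pi^{-2}\cP_L$. Each of $z_1,\dots,z_n$ is itself a product of powers of the $\varphi_k$. Hence \eqref{LV} holds for $i\geq1$ with suitable constants $A_{ij}$, which we take to be zero for $j\leq2$.

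The remaining species $\Z_0$ supplies the instability. For $\Lambda>0$ set
\[
z_0=z_1,\qquad A_{00}=\Lambda,\quad A_{01}=-\Lambda,\quad A_{02}=0,\quad A_{0j}=A_{1j}\ \ (j\geq3).
\]
Then \eqref{LV} holds for $i=0$ too, and we have a profile. No other equation of $\cR$ involves $z_0$. So the linearised system has solutions whose only nonzero component is that of $\Z_0$, and this component obeys
\[
H_1v=V_0v,\qquad V_0=\frac{H_1z_1}{z_1}+\Lambda U_1^{p-2}z_1\geq\frac{C^{-1}\Lambda-C}{\rho},
\]
with $C$ independent of $\Lambda$. Let $w=(1-|x|^2/t)_+$ and $\underline v=tw^2$, a $C^1$ function on $t\geq1$. Where $w>0$ we have $\rho\leq\sqrt2\,t$ and
\[
H_1\underline v=-w^2+(4N+10)w-8\leq\tfrac1{32}(4N+10)^2w^2.
\]
For large $\Lambda$, then, $\underline v$ is a subsolution. The solution with $v(\cdot,1)=\underline v(\cdot,1)$ satisfies $v(0,t)\geq t$, so the profile is unstable.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{secproof}

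Apply Corollary~\ref{close} to the network in Lemma~\ref{cat}. The resulting $\cR'$ does not depend on $\Omega$. Translate $x_1$ to $0$, and let $c^s=(u^s,y^s)$ be the solutions from Theorem~\ref{inherit}, restricted to $[-T/2,T]$. Their common value at $-T/2$ is smooth and positive. After a shift of time, (i) and (ii) hold with $t_1=T/2$ and $t_2=3T/2$.

We verify (iii) before making this shift. By \eqref{asym}, all concentrations are at most $C\rho^{-a}$. All reaction rates are at most $C\rho^{-1-a}$, which is integrable since $a<N/2$. Let $\vartheta_r$ be a smooth, nondecreasing function of $\rho/r$, equal to $0$ for $\rho\leq r$ and to $1$ for $\rho\geq2r$. Then $|\partial_t\vartheta_r|+|\Delta\vartheta_r|+|\nabla\vartheta_r|^2\leq C/r$.

Off $O$, the quantity $-\sum_iH_{d_i}e_i$ equals the nonnegative integrand on the right of \eqref{balance}. Multiply this identity by $\vartheta_r$ and integrate by parts. The terms with derivatives of $\vartheta_r$ are $O(r^{N/2-a}|\log r|)$. Letting $r\to0$ gives \eqref{balance}, by monotone convergence. In particular $\sqrt{c_i}\in L^2_tH^1_x$ and $\nabla c_i\in L^1$. The same cut-off, applied to \eqref{RD}, gives the weak formulation. This proves (iii).

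By \eqref{asym}, the concentration of $\X_1$ tends to infinity at $O$. If $\xi$ has compactly supported derivative, $\xi(c^s)$ is therefore constant near $O$, and the renormalised equation holds classically. Finally, continue each $c^s$ from its smooth value at time $T$ using \cite[Theorem~1]{F15}. The renormalised identities on the two time intervals add, so the result is a global renormalised solution. \qed

\section{Conclusions and extensions}

We have shown that weak--strong uniqueness for mass action systems with diffusion cannot be upgraded to uniqueness, even for smooth data and networks of deficiency zero. Splitting reactions allowed us to treat the dynamics and the thermodynamic constraints separately.

The networks are designed for the purpose. Some of their rate constants are specially chosen, and we have not estimated the number of species. It would be interesting to find the smallest networks with nonuniqueness, and to decide whether it occurs for an open set of smooth initial data. We also do not know which of the solutions $c^s$ arise as limits of stochastic particle models, or whether such a limit can remain random after the singularity.

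\appendix
\section{Proof of Theorem~\ref{inherit}}\label{app}

We use the following notation.
\begin{enumerate}
\item $V=f'(U)$. The entry $V_{ij}$ has weight $1+a_i-a_j$, and vanishes if $i$ or $j$ is a by-product. We put $\mathcal L=\partial_t-D\Delta-V$, and let $K$ act as $K_{d_i}$ on the $i$th component.
\item For $0<\gamma<\min_ia_i$, put $\mu_i=a_i-\gamma$. On a given subset of $\R^{N+1}\setminus\{O\}$, let $\cE_\sigma$ be the Banach space of Borel functions with norm $\|h\|_\sigma=\max_i\sup\rho^{\mu_i+\sigma}|h_i|$. Then $V\colon\cE_0\to\cE_1$ is bounded, and so is $K\colon\cE_1\to\cE_0$, by \eqref{K}.
\item A map between spaces of functions is \emph{causal} if its output for $t<0$ depends only on its input for $t<0$.
\end{enumerate}

\subsection{The linear problem on the whole space}

In this subsection only the components of old species are considered.

\begin{lemma}\label{linwhole}
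For all $\gamma$ outside a countable set:
\begin{enumerate}
\item[(i)] there is a bounded, causal, linear map $S_\infty\colon\cE_1\to\cE_0$ on $\R^{N+1}\setminus\{O\}$ such that $v=S_\infty h$ satisfies $v=K(Vv+h)$;
\item[(ii)] there is a nonzero $\psi\in\cE_0$ on $\{t\leq1\}$, vanishing for $t\leq0$, with $\psi=KV\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: period maps.} We treat the two half-spaces together. For $t<0$ take $(t_0,q,\nu)=(-1,\frac14,0)$, and for $t>0$ take $(t_0,q,\nu)=(1,4,1)$. Let $I=[t_0,qt_0]$. Let $B$ be the space of continuous functions on $\R^N$ with finite norm $\max_i\sup(1+|x|^2)^\nu|\phi_i|$, and put $\bar a=\max_ia_i<1$.

On $I$ we have $|V|\leq C(1+|x|^2)^{\bar a-1}$. For $\phi\in B$, solve $\mathcal Lv=0$ on $I$ with $v(\cdot,t_0)=\phi$, and define
\[
(\mathcal M\phi)_i(x)=q^{a_i}v_i(\sqrt q\,x,qt_0).
\]
Duhamel's formula and the decay of $V$ give, uniformly for $\|\phi\|_B\leq1$,
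\[
|v(\cdot,qt_0)|+|\nabla v(\cdot,qt_0)|\leq C,\qquad|v_i(x,qt_0)|\leq(1+o(1))|x|^{-2\nu}\quad(|x|\to\infty).
\]
Multiplying $\mathcal M\phi$ by a cut-off equal to $1$ on a large ball defines a compact operator, by the Arzel\`a--Ascoli theorem. The remainder has norm at most $\max_iq^{a_i-\nu}+o(1)$ as the ball grows. So, outside the closed disc of radius $\max_iq^{a_i-\nu}$, the spectrum of $\mathcal M$ is countable. In both cases this radius is less than $q^\gamma$, and $\mathcal M$ does not depend on $\gamma$. After excluding countably many $\gamma$, the operator $\mathcal M_\gamma=q^{-\gamma}\mathcal M$ has no spectrum on the unit circle. Let $P_{\rm s}$ and $P_{\rm u}$ be its spectral projections for the inside and outside of that circle.

\emph{Step 2: solving on a half-space.} Let $\|h\|_1\leq1$. For $k\in\mathbb Z$, the equation $\mathcal Lv=h$ is invariant under
\[
v_i^{(k)}(x,t)=q^{k\mu_i}v_i(q^{k/2}x,q^kt),\qquad h_i^{(k)}(x,t)=q^{k(\mu_i+1)}h_i(q^{k/2}x,q^kt).
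\]
On $I$ we have $|h^{(k)}|\leq C(1+|x|^2)^{-1}$. With $\phi_k=v^{(k)}(\cdot,t_0)$, solving $\mathcal Lv=h$ on the half-space thus amounts to solving $\phi_{k+1}=\mathcal M_\gamma\phi_k+g_k$, where $g_k$ is linear in $h$ and $\|g_k\|_B\leq C$. A bounded solution is
\[
\phi_k=\sum_{j<k}\mathcal M_\gamma^{k-1-j}P_{\rm s}g_j-\sum_{j\geq k}\mathcal M_\gamma^{k-1-j}P_{\rm u}g_j.
\]
The corresponding $v$ is linear in $h$ and satisfies
\begin{equation}\label{half}
|v_i|\leq C|t|^{-\mu_i}(|t|/\rho)^\nu.
\end{equation}

\emph{Step 3: negative times.} By \eqref{half}, $v\to0$ uniformly as $t\to-\infty$, so $v=K(Vv+h)$ for $t<0$. Since $\rho\geq|t|$, \eqref{half} also gives $|(Vv+h)_i|\leq C\rho^{\bar a-\mu_i-1}|t|^{-\bar a}$. For $t'<t<0$,
\[
\rho(x,t')\leq C\rho(x',t')\Big(1+\frac{|x-x'|^2}{t-t'}\Big),\qquad\rho(x,t')\geq\max\{\rho(x,t),|t'|\}.
\]
Inserting these in the Gaussian integral defining $K$, we obtain
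\[
|v_i(x,t)|\leq C\int_0^\infty\max\{\rho(x,t),\tau\}^{\bar a-\mu_i-1}\tau^{-\bar a}\,d\tau\leq C\rho(x,t)^{-\mu_i}.
\]

\emph{Step 4: positive times.} Here \eqref{half} gives $|v_i|\leq Ct^{1-\mu_i}/\rho\leq C\rho^{-\mu_i}$ directly. As $t\downarrow0$, $v_i(x,t)\to0$ for $x\neq0$, and $v_i$ is dominated by the locally integrable function $C|x|^{-2\mu_i}$. Letting the initial time in Duhamel's formula tend to $0$ gives $v=K(\mathbf 1_{t>0}(Vv+h))$.

\emph{Step 5: conclusion.} Let $v^-$ be the solution for $t<0$ with source $h$, and extend it to all times by $v^1=K(\mathbf 1_{t<0}(Vv^-+h))$. Let $v^+$ be the solution for $t>0$ with source $h+Vv^1$, extended by zero. Then $S_\infty h=v^1+v^+$ satisfies (i).

For (ii), consider $t>0$. If $P_{\rm u}=0$, every solution of $\mathcal Lv=0$ with $v(\cdot,1)\in B$ would satisfy $|v_i|\leq Ct^{-\mu_i}$ for $t\geq1$, contradicting instability. So there is a real $\phi_0\neq0$ in the range of $P_{\rm u}$. The sequence $\phi_k=\mathcal M_\gamma^k\phi_0$ $(k\leq0)$ is bounded. It defines a solution $\psi$ of $\mathcal L\psi=0$ on $0<t\leq1$ obeying \eqref{half}, and Step~4 applies to it.
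\end{proof}

\subsection{The linear problems on a bounded domain}

Let $Q=(\overline\Omega\times[-T,T])\setminus\{O\}$, with $T\leq1$. From now on constants are independent of $T$, and $o(1)$ refers to $T\to0$. Note that $\rho\leq C$ on $Q$.

Let $K_\Omega h$ be the solution of the Neumann heat equation with source $h$ and zero value at $t=-T$, given by Duhamel's formula with the appropriate diffusion constants. An equation $\partial_tv-D\Delta v=h$ on $Q$ will mean that $v-K_\Omega h$ is the Neumann heat flow of a continuous initial value. The Neumann kernel has a Gaussian upper bound for bounded times \cite[Section~3.2]{Davies}, so $K_\Omega$ obeys the first estimate in \eqref{K}.

For $\omega>\gamma$ and any $r>0$,
\begin{equation}\label{interp}
\rho^{\gamma-\omega}\leq r^\gamma\rho^{-\omega}+r^{\gamma-\omega}.
\end{equation}
Since $K_\Omega1\leq2T$, taking first $r$ and then $T$ small gives
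\begin{equation}\label{small}
\|K_\Omega h\|_0\leq o(1)\|h\|_{1-\gamma}.
\end{equation}
Fix $\chi\in C_c^\infty(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ near $0$.

\begin{lemma}\label{lindomain}
Let $\gamma$ be as in Lemma~\ref{linwhole}, and let $T$ be small. There is a causal linear map $S\colon\cE_{1-\gamma}\to\cE_0$ on $Q$, of norm $o(1)$, with $\mathcal LSh=h$. The by-product components of $Sh$ vanish at $t=-T$. There is also a function $\hat\psi$, vanishing for $t<0$, with $\mathcal L\hat\psi=0$ and $\|\hat\psi\|_0=\frac12$.
\end{lemma}

\begin{proof}
On the by-products take $S=K_\Omega$ and $\hat\psi=0$. For the old species, extend $h\in\cE_1$ by zero and put $\phi=S_\infty h$. By \eqref{K},
\[
g:=h-\mathcal L(\chi\phi)=(1-\chi)h+D(2\nabla\chi\cdot\nabla\phi+\phi\Delta\chi)
\]
satisfies $|g|\leq C\|h\|_1$. Hence $S_1h=\chi\phi+K_\Omega g$ satisfies
\[
\mathcal LS_1h=h-VK_\Omega g,\qquad\|VK_\Omega g\|_1\leq CT\|h\|_1.
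\]
For small $T$, a Neumann series gives a causal right inverse $S_2\colon\cE_1\to\cE_0$ of $\mathcal L$ with norm at most $C$. Then $S=K_\Omega+S_2VK_\Omega$ is also a right inverse, and it has the stated norm by \eqref{small}.

Next let $\psi^T_i(x,t)=T^{-\mu_i}\psi_i(x/\sqrt T,t/T)$. This satisfies $\psi^T=KV\psi^T$ for $t\leq T$, and has the same norm as $\psi$. Evaluating at the image of a point where $\psi\neq0$ shows that $\|\chi\psi^T\|_0\geq C^{-1}$ on $Q$ for small $T$. By \eqref{K}, $|\mathcal L(\chi\psi^T)|\leq C$. So $\chi\psi^T-S\mathcal L(\chi\psi^T)$ is nonzero for small $T$, and we normalise it to obtain $\hat\psi$.
\end{proof}

The next lemma expresses the fast relaxation of an intermediate.

\begin{lemma}\label{damp}
Let $\gamma<\omega<1+N/2$, and let $C^{-1}\rho^{-\omega}\leq\kappa\leq C\rho^{-\omega}$ on $Q$. There is a causal linear map $K^\kappa$, defined on scalar functions $g$ with $\rho^\omega g$ bounded, such that $y=K^\kappa g$ satisfies $y=K_\Omega(g-\kappa y)$ and
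\[
\sup|y|\leq C\sup\rho^\omega|g|,\qquad\sup|y|\leq o(1)\sup\rho^{\omega-\gamma}|g|.
\]
\end{lemma}

\begin{proof}
Let $y_k$ solve the problem with $\kappa$ and $g$ both multiplied by $\mathbf 1_{\rho>1/k}$. If $|g|\leq C_1\kappa+C_2$, the maximum principle gives $|y_k|\leq C_1+2TC_2$. Together with \eqref{interp}, this yields both bounds for $y_k$. For $l>k$, the maximum principle also gives $|y_l-y_k|\leq C'K_\Omega(\rho^{-\omega}\mathbf 1_{\rho\leq1/k})$, with $C'$ depending on $g$. This tends to zero at every point of $Q$, since $\rho^{-\omega}$ is integrable. The limit of $y_k$ has the required properties, by dominated convergence.
\end{proof}

\subsection{The nonlinear problem}

Choose $\gamma$ as in Lemma~\ref{linwhole}, and so small that $2\gamma\leq\min_ia_i$, that $\wt(\alpha_r')<\omega_r-\gamma$ for each $r$, and that every monomial of $\Phi_i-f_i$ has weight at most $a_i+1-2\gamma$.

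We first evaluate all reaction rates at $(u_+,y)$, where $u_+$ is the componentwise positive part, and later show that this makes no difference. As in \cite{Banaji}, we pass to the variable $u+\sum_r\zeta_ry_r$. By (H3), it satisfies
\[
(\partial_t-D\Delta)\Big(u+\sum_r\zeta_ry_r\Big)=\Phi(u_+,y),
\]
from which the fast rates $\tilde\jmath_r$ have disappeared. Put $\bar U_i=\chi U_i+1-\chi$ for old species, and $\bar U_i=1$ for by-products. For old species, $\bar U_i$ is comparable to $\rho^{-a_i}$ on $Q$. So $\kappa_r=\ell_r\bar U^{\beta_r}$ is comparable to $\rho^{-\omega_r}$. Writing
\[
u=\bar U+v-\sum_r\zeta_ry_r,
\]
and $d_r'$ for the diffusion constant of $\Y_r$, the system becomes
\begin{align*}
\mathcal Lv&=\mathcal N(v,y):=\Phi(u_+,y)-(\partial_t-D\Delta)\bar U-Vv,\\
(\partial_t-d_r'\Delta+\kappa_r)y_r&=\mathcal G_r(v,y):=k_ru_+^{\alpha_r}+\ell_r'u_+^{\beta_r'}-k_r'u_+^{\alpha_r'}y_r-\ell_r\big(u_+^{\beta_r}-\bar U^{\beta_r}\big)y_r.
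\end{align*}

\emph{Estimates.} By (H2), $|\mathcal G_r(0,0)|\leq C\rho^{-\omega_r}$. Hence $|K^{\kappa_r}\mathcal G_r(0,0)|\leq C_0$ for some $C_0$ independent of $T$. Let
\[
\mathcal B=\{(v,y):\ \|v\|_0\leq1,\ \max_r\sup|y_r|\leq C_0+1\},
\]
with the metric given by the sum of these two norms. On $\mathcal B$ we have $|u_i-\bar U_i|\leq C\rho^{\gamma-a_i}$, and $u_i$ is Lipschitz in $(v,y)$ with constant $C\rho^{\gamma-a_i}$. We claim that:
\begin{enumerate}
\item[(a)] $\mathcal N\colon\mathcal B\to\cE_{1-\gamma}$ is bounded and Lipschitz, uniformly in $T$;
\item[(b)] $\mathcal G_r$ is Lipschitz on $\mathcal B$, with pointwise constant $C\rho^{\gamma-\omega_r}$.
\end{enumerate}
Fix $r_0>0$, independent of $T$, so small that on $\{\rho<r_0\}$ we have $\chi=1$ and the old components of $u$ are positive throughout $\mathcal B$. On $\{\rho\geq r_0\}$ all quantities are bounded, and both claims are immediate. On $\{\rho<r_0\}$,
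\[
\mathcal N=\big[f(u)-f(U)-V(u-U)\big]-V\sum_r\zeta_ry_r+(\Phi-f)(u_+,y).
\]
The $i$th component of each of the three terms, and its Lipschitz constant, is at most $C\rho^{2\gamma-a_i-1}$. For the first term this follows from Taylor's theorem, since $\partial_j\partial_kf_i$ is zero or has weight $1+a_i-a_j-a_k$. For the other two it follows from the choice of $\gamma$. This proves (a).

For (b), a monomial $u_+^\alpha$ is at most $C\rho^{-\wt(\alpha)}$ and has Lipschitz constant $C\rho^{\gamma-\wt(\alpha)}$. Also $|u_+^{\beta_r}-\bar U^{\beta_r}|\leq C\rho^{\gamma-\omega_r}$. The claim now follows, term by term, from (H2) and the choice of $\gamma$.

\emph{The family of solutions.} By (a), (b) and Lemmas~\ref{lindomain} and~\ref{damp}, for small $T$ and all $s\in[0,1]$ the map
\[
(v,y)\longmapsto\Big(s\hat\psi+S\mathcal N(v,y),\ \big(K^{\kappa_r}\mathcal G_r(v,y)\big)_r\Big)
\]
is a contraction of $\mathcal B$ into itself. Let $(v^s,y^s)$ be its fixed point, and define $u^s$ accordingly. Then \eqref{asym} holds. The pair $(u^s,y^s)$ determines $s\hat\psi=v^s-S\mathcal N(v^s,y^s)$, so different values of $s$ give different solutions. The map is causal and $\hat\psi$ vanishes for $t<0$. Its iterates starting from $(0,0)$, and hence their limits, are therefore independent of $s$ for $t<0$.

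\emph{Positivity and smoothness.} At $t=-T$ we have $y=0$ and $u=\bar U+S\mathcal N$. So the by-products equal $1$, and the old species are positive for small $T$, because $\|S\mathcal N\|_0=o(1)$.

A solution $w$ of the scalar Neumann heat equation with integrable source $h$ obeys Kato's inequality
\[
\int_\Omega w_-(t)\leq\int_\Omega w_-(-T)-\int_{-T}^t\!\int_{\{w<0\}}h.
\]
All our sources are integrable, since $a_i<N/2$ and $\omega_r<1+N/2$. Where $y_r<0$, its source $(j_r-\tilde\jmath_r)(u_+,y)$ is nonnegative. So $y\geq0$, and all reaction rates are nonnegative. Where $u_i<0$, every reaction consuming the $i$th species has rate zero, so the source of $u_i$ is nonnegative. Hence $u\geq0$, and $(u,y)$ solves the unmodified system.

The solution is locally bounded on $Q$, so it is smooth there for $t>-T$, by parabolic regularity. Each component $w$ locally satisfies an inequality $H_{d'}w\geq-Cw$, where $d'$ is its diffusion constant. The strong maximum principle and Hopf's lemma give $u>0$ on $Q$. They then give $y>0$ for $t>-T$, since $\Y_r$ is produced at a positive rate. This completes the proof. \qed

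\end{document}
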